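\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ue}{\mathbf{u}_e}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\np}{\nabla^\perp}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
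\newcommand{\step}[1]{\medskip\noindent\textit{#1}\smallskip\par}

\title{Steady Prandtl Layers on Intervals of Arbitrary Length:\\ General Euler Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the steady Prandtl expansion on $(0,L)\times(0,\infty)$ for every $L$ such that the Prandtl layer is smooth and attached on $[0,L]$. The wall may be moving or at rest. The Euler flow need not be close to a shear flow, and we assume no monotonicity, no concavity, and no sign for the pressure gradient. The velocity is prescribed on the whole boundary, up to a finite-dimensional correction on an arbitrarily small piece of the outflow edge. This correction is absent for nondegenerate Euler flows, which include all shear flows.
\end{abstract}

\section{Introduction}

Let $\Omega=(0,L)\times(0,\infty)$, with coordinates $(x,Y)$. We study the stationary Navier--Stokes system for $\bU^{NS}=[U^{NS},V^{NS}]$,
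\begin{equation}\label{NS}
\begin{gathered}
\bU^{NS}\cdot\nabla\bU^{NS}+\nabla P^{NS}=\eps\Delta\bU^{NS},\qquad \dv\bU^{NS}=0\qquad\text{in }\Omega,\\
\bU^{NS}|_{Y=0}=[u_b,0].
\end{gathered}
\end{equation}
The constant $u_b\ge0$ is the speed of the wall, so that $u_b=0$ is the classical no-slip condition. Fluid enters through $x=0$ and leaves through $x=L$.

Prandtl's theory predicts that, as $\eps\to0$, solutions are described by an Euler flow $[u_e,v_e]$ and a layer of width $\sqrt\eps$:
\begin{equation}\label{ansatz}
U^{NS}=u_e(x,Y)+u^0_p\Big(x,\frac{Y}{\sqrt\eps}\Big)+\mathcal O(\sqrt\eps),\qquad V^{NS}=v_e(x,Y)+\mathcal O(\sqrt\eps).
\end{equation}
For non-shear flows and $u_b>0$, Iyer \cite{I1} proved \eqref{ansatz} under two smallness assumptions, $L\ll1$ and $\|v_e/Y\|_{L^\infty}\ll1$. One expects the true obstruction to be separation of the layer. In this article we remove both smallness assumptions, allow $u_b=0$, and construct solutions obeying \eqref{ansatz} on any interval that precedes separation.

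\subsection*{Boundary Layer Expansions}

Put $h=\sqrt\eps$, $y=Y/h$ and $\np=[\p_Y,-\p_x]$. Let $\Sc$ be the space of smooth functions on $[0,L]\times[0,\infty)$ which, with all their derivatives, decay faster than any power of the second variable. We make two hypotheses.

\medskip\noindent\textbf{(E)} The field $\ue=[u_e,v_e]$ is a smooth steady Euler flow on $\bar\Omega$ with pressure $P_e$, and
\[
0<c_0\le u_e\le C_0,\qquad v_e|_{Y=0}=0,\qquad v_e,\ \nabla u_e\in\Sc .
\]
In particular $u_e-u_\infty\in\Sc$ for a constant $u_\infty>0$.

\medskip\noindent\textbf{(P)} With $U_0(x)=u_e(x,0)$, the function $\bar u=U_0+u_p^0$, $u^0_p\in\Sc$, solves the Prandtl equation
\begin{equation}\label{Pr}
\bar u\bar u_x+\bar v\bar u_y-\bar u_{yy}=U_0U_0',\qquad \bar v=-\int_0^y\bar u_x,\qquad \bar u(x,0)=u_b .
\end{equation}
It is attached on $[0,L]$: we have $\bar u>0$ for $y>0$, and $\bar u_y(x,0)>0$ if $u_b=0$.

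\medskip
Set $\psi_e^0=\int_0^Yu_e$ and $\psi_p^0=-\int_y^\infty u_p^0$. An \emph{expansion of order $N$} is a field
\begin{equation}\label{exp}
\bU=[U,V]=\np\Psi,\qquad \Psi=\sum_{k=0}^{N+1}h^k\psi_e^k(x,Y)+\sum_{k=0}^Nh^{k+1}\psi_p^k(x,y),
\end{equation}
whose correctors $\psi^k_e,\psi^k_p\in\Sc$, $k\ge1$, are independent of $\eps$ and satisfy the usual wall conditions and linearized Euler and Prandtl equations, \eqref{wall}--\eqref{inner}. Their lateral boundary values are not restricted in any other way. Under (E) and (P), expansions of every order exist (Proposition \ref{p.exist}).

\subsection*{Main Theorem}

Remainders are measured in the norm
\[
\|\bw\|_\X:=\|\bw\|_{L^2}+\eps^{\frac12}\|\nabla\bw\|_{L^2}+\eps^{\frac32}\|\nabla^2\bw\|_{L^2}.
\]

\begin{theorem}\label{t.main}
Let $L>0$ and $u_b\ge0$ be arbitrary, and assume (E) and (P). Fix an expansion $\bU$ of order $N\ge2$, an exponent $\frac54<\gamma\le\frac{N+1}2$, and a nonempty open interval $I\subset(0,\infty)$. There are $\eps_0,C>0$ and a finite-dimensional space $E\subset C_c^\infty(I;\mathbb R^2)$ with the following property.

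Let $0<\eps\le\eps_0$, and let $\bg$ be a divergence-free field with $\bg|_{Y=0}=0$ and $\|\bg\|_{H^2(\Omega)}\le\eps^\gamma$. Then \eqref{NS} has a solution such that, for some $\mathbf e\in E$,
\begin{equation}\label{BC}
\bU^{NS}=\bU+\bg\ \text{ on }\{x=0\},\qquad \bU^{NS}=\bU+\bg+\mathbf e\ \text{ on }\{x=L\},
\end{equation}
and
\begin{equation}\label{mainest}
\|\bU^{NS}-\bU\|_\X+\eps^{\frac34}\|\bU^{NS}-\bU\|_{L^\infty}+\|\mathbf e\|_{L^\infty}\le C\eps^\gamma .
\end{equation}
\end{theorem}

Since $\gamma-\frac34>\frac12$, we obtain \eqref{ansatz}.

\begin{corollary}
These solutions satisfy
\[
\|U^{NS}-u_e-u^0_p\|_{L^\infty}+\|V^{NS}-v_e\|_{L^\infty}\le C\sqrt\eps .
\]
\end{corollary}

The correction $\mathbf e$ can be dropped under a condition on the Euler flow alone. Put $q=\Delta u_e/u_e$.

\begin{definition}\label{d.nondeg}
The flow $\ue$ is \emph{nondegenerate} if $\zeta=0$ is the only $\zeta\in H^1_0(\Omega)$ for which $\sigma=\ue\cdot\nabla\zeta$ satisfies
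\begin{equation}\label{adjE}
\Delta\sigma=q\sigma\ \text{ in }\Omega,\qquad \sigma=0\ \text{ on }\{Y=0\}\cup\{x=L\}.
\end{equation}
The boundary condition means that $\rho\sigma\in H^1_0(\Omega)$ for all $\rho=\rho(x)\in C_c^\infty((0,L])$.
\end{definition}

This is the adjoint of the linearized Euler problem in which the velocity is given at the inflow and its normal component elsewhere.

\begin{theorem}\label{t.dir}
Theorem \ref{t.main} holds with $E=\{0\}$ in each of the following cases.
\begin{enumerate}
\item[(a)] The flow $\ue$ is nondegenerate.
\item[(b)] $|v_e|\le u_e$ and $L\|\nabla P_e\|_{L^\infty}\le\kappa$, where $\kappa>0$ depends only on $c_0,C_0$. This includes every shear flow, for every $L$.
\item[(c)] $\Omega$ is replaced by $(0,\ell)\times(0,\infty)$ with $\ell$ small enough.
\end{enumerate}
In these cases there is $\delta>0$, independent of $\eps$, such that the solution of \eqref{NS}, \eqref{BC} is unique among those with $\|\bU^{NS}-\bU\|_\X\le\delta\eps^{5/4}$.
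\end{theorem}

\begin{remark}
Hypothesis (E) is that of \cite{I1} with the smallness deleted. Examples far from shear are the potential flows $u_e-iv_e=\exp\big(ae^{(x+iY)^2/L^2}\big)$, $|a|<\frac{\pi}{2e}$. Their wall pressure gradient is favorable for $a>0$ and adverse for $a<0$. Hypothesis (P) is the one made in \cite{GZ2} on a short interval. Oleinik's solutions \cite{OS} remain attached for all $x$ under a favorable gradient; for their smoothness see \cite{GI2,WZ}. Under an adverse gradient they may separate \cite{DM,SWZ}, and then $L$ must lie before the separation point.
\end{remark}

\begin{remark}
We do not know whether degenerate flows exist. We prescribe the velocity at the outflow, as in \cite{GZ1,GZ2}. The stress condition of \cite{I1}, and the larger perturbations of the data admitted there, are not treated. We keep the decay of $v_e$ assumed in \cite{I1}, which \cite{GZ2} does not require.
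\end{remark}

We now compare with earlier work. Over a moving plate, the expansion was justified by Guo and Nguyen \cite{GN} for shear flows and small $L$. Iyer treated nearly shear flows for small $L$ in \cite{I1}, and a constant flow with small mismatch on the half-line in \cite{I2}. For a wall at rest, Guo and Iyer \cite{GI1} treated shear flows and small $L$, and Iyer and Masmoudi \cite{IM} treated layers near Blasius on the half-line.

The closest results are two theorems of Gao and Zhang, both for $u_b=0$. In \cite{GZ2} the Euler flow is general, but $L$ is small; case (c) above is their regime. In \cite{GZ1} the length is arbitrary, but the Euler flow is a shear flow or a small perturbation of one, and the layer must satisfy $\bar u_y>0$ and $\bar u_{yy}\le0$. Concavity rules out any adverse pressure gradient, because $\bar u_{yy}(x,0)=\p_xP_e(x,0)$ when $u_b=0$. Theorem \ref{t.main} has none of these restrictions. Theorem \ref{t.dir}(b) is new already for shear flows, since the layer may be neither monotone nor concave.

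Other settings include forced periodic shear layers \cite{GM,CWZ}, convergent channels \cite{GX}, short axisymmetric pipes \cite{GLMZ}, and walls with strong suction \cite{MW}.

\subsection*{Overview of Proof}

Let $B(\phi,\zeta)$ be the bilinear form of the linearized equation, written for stream functions. We estimate the \emph{adjoint} unknown $\zeta$, by taking $\phi=WU\zeta$ with a weight $W$. The pairing of $\phi$ with the quotient $\phi/U$ and a weight $L-x$ is due to Gao and Zhang \cite{GZ1}, following the quotients of \cite{GN,GI1}. In the adjoint form the multiplier satisfies all boundary conditions.

Our first step is to choose $W=e^{K\theta}$, where $\nabla\theta$ is parallel to $\ue$. This direction makes the leading quadratic form positive however large $v_e$ is. A large $K$ absorbs all first-order errors coming from the layer, whatever its shape. The result is a G\aa rding inequality that is uniform in $\eps$:
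\[
\|\nabla\zeta\|_{L^2}^2+\eps\|\sqrt U\nabla^2\zeta\|_{L^2}^2\lesssim B(WU\zeta,\zeta)+\|\zeta\|_{L^2}^2 .
\]
The last term has a large constant, and it can be absorbed directly only for small $L$.

Our second step removes this term by compactness. The $L^2$ norm of the stream function does not see the boundary layer. A sequence of approximate null vectors therefore converges to a nonzero solution of the adjoint linearized \emph{Euler} equation. Such a solution is excluded either by nondegeneracy or, once finitely many outflow parameters are left free, by unique continuation. This is the compactness--uniqueness scheme of control theory \cite{Li}. A different compactness argument for steady layers appears in \cite{GI3}.

\subsection*{Notation}

We write $\|\cdot\|$ for the $L^2(\Omega)$ norm, $\jY=1+Y$, and $\curl\bff=\p_Yf_1-\p_xf_2$. Constants in $\lesssim$ may depend on $L$ and on the profiles, but not on $\eps$, which is always small. We fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $\zeta\in H^1_0(\Omega)$ we use freely the inequalities of Poincar\'e and Hardy,
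\[
\|\zeta\|\le L\|\zeta_x\|,\qquad \|\zeta/Y\|\le2\|\zeta_Y\|,\qquad \|\zeta/x\|+\|\zeta/(L-x)\|\le4\|\zeta_x\| .
\]

\section{Energy Identity}

By Lemma \ref{l.prof}, for all $j,k,M\ge0$,
\begin{gather}
|\p_x^j\p_Y^k(U-u_\infty)|\lesssim\jY^{-M}+h^{-k}\langle y\rangle^{-M},\qquad |\p_x^jV|\lesssim Y\jY^{-M},\label{b1}\\
U\gtrsim\min(1,y),\qquad \Big|\frac VU-\frac{v_e}{u_e}\Big|\lesssim h .\label{b2}
\end{gather}
Derivatives of $V$ in $Y$ are controlled through $V_Y=-U_x$. Moreover, $\bU\to\ue$ with all derivatives, uniformly on $\{Y\ge\delta\}$, for each $\delta>0$.

The linearized operator and its curl are
\[
\mathbb L\bw=\bU\cdot\nabla\bw+\bw\cdot\nabla\bU-\eps\Delta\bw,\qquad
\Lc\phi=\bU\cdot\nabla\Delta\phi+\np\phi\cdot\nabla\Delta\Psi-\eps\Delta^2\phi .
\]
For $\phi\in H^2(\Omega)$ and $\zeta\in H^2_0(\Omega)$, define
\[
B(\phi,\zeta)=\eps\int\nabla^2\phi:\nabla^2\zeta+\int\big(\bU\cdot\nabla\np\phi+\np\phi\cdot\nabla\bU\big)\cdot\np\zeta .
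\]
For smooth $\phi$ with bounded support, $B(\phi,\zeta)=\int\mathbb L\np\phi\cdot\np\zeta=-\int\zeta\,\Lc\phi$. On $H^2_0(\Omega)$ we use the quantities
\begin{gather*}
\|\phi\|_\eps^2=\|\nabla\phi\|^2+\eps\|\nabla^2\phi\|^2,\qquad [\zeta]^2=\|\nabla\zeta\|^2+\eps\|\sqrt U\nabla^2\zeta\|^2,\\
|\zeta|_*=\sup\{B(\phi,\zeta):\phi\in H^2_0(\Omega),\ \|\phi\|_\eps\le1\}.
\end{gather*}
By \eqref{b1}, the functions $Y\nabla U$, $h\nabla U$ and $hY\nabla^2U$ are uniformly bounded. Hardy's inequality then gives
\begin{equation}\label{mult}
\|WU\zeta\|_\eps\lesssim\|W\|_{C^2}[\zeta].
\end{equation}

Set $\bb=[b_1,b_2]=U\bU$ and, for $\eta\in\mathbb R^2$,
\[
\mathcal Q_W(\eta)=\tfrac12(\bb\cdot\nabla W)|\eta|^2+(\nabla W\cdot\eta)(\bb\cdot\eta).
\]

\begin{proposition}\label{p.id}
Let $W\ge0$ be smooth with $\|W\|_{C^3(\bar\Omega)}<\infty$. For $\zeta\in H^2_0(\Omega)$,
\begin{equation}\label{id}
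B(WU\zeta,\zeta)=\eps\int WU|\nabla^2\zeta|^2+\int\mathcal Q_W(\nabla\zeta)+\mathcal R_W,
\end{equation}
where, with a constant independent of $W$,
\begin{align}
|\mathcal R_W|\lesssim{}&\int\frac W\jY\Big(|\nabla\zeta|+\frac{|\zeta|}Y\Big)|\nabla\zeta|
+\int\Big(\frac{|\nabla W|}\jY+|\nabla^2W|\Big)|\zeta||\nabla\zeta|\nonumber\\
&+h\|\nabla W\|_{C^2}\|\nabla\zeta\|^2 .\label{RW}
\end{align}
\end{proposition}

\begin{proof}
By density we may take $\zeta\in C_c^\infty(\Omega)$, so no boundary terms occur. Write $G=W\zeta$ and $\phi=UG$.

\step{Step 1: Convective Terms}
With $\bw=\np\phi$, the second integral in $B$ is $-\int(\bU\otimes\bw+\bw\otimes\bU):\nabla\np\zeta$. This equals $I_U+I_V$, where
\begin{align*}
I_U&=\int U\big[-2\phi_Y\zeta_{xY}+\phi_x(\zeta_{YY}-\zeta_{xx})\big],\\
I_V&=\int V\big[-2\phi_x\zeta_{xY}-\phi_Y(\zeta_{YY}-\zeta_{xx})\big].
\end{align*}
In $I_U$ we insert $U\nabla\phi=b_1\nabla G+\frac12G\nabla b_1$ and use
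\begin{align*}
\int b_1G_x\zeta_{YY}&=\int -b_{1Y}G_x\zeta_Y+b_1G_Y\zeta_{xY}+b_{1x}G_Y\zeta_Y,\\
-\int b_{1Y}G\zeta_{xY}&=\int b_{1Y}G_x\zeta_Y+b_{1xY}G\zeta_Y .
\end{align*}
The two terms containing $b_{1Y}G_x\zeta_Y$, which are of size $h^{-1}$, cancel. What remains is
\[
I_U=-\int b_1\nabla G\cdot\nabla\zeta_x+\int\nabla(UU_xG)\cdot\nabla\zeta .
\]
In $I_V$ we insert $V\nabla\phi=b_2\nabla G+GV\nabla U$ and use
\[
\int b_2G_Y\zeta_{xx}=\int b_2G_x\zeta_{xY}+(b_{2Y}G_x-b_{2x}G_Y)\zeta_x .
\]
This gives
\begin{align*}
I_V={}&-\int b_2\nabla G\cdot\nabla\zeta_Y+\int(b_{2Y}G_x-b_{2x}G_Y)\zeta_x\\
&+\int2(VU_xG)_x\zeta_Y+(VU_YG)_Y\zeta_Y-(VU_YG)_x\zeta_x .
\end{align*}
By \eqref{b1}, each $c\in\{UU_x,VU_x,VU_Y\}$ satisfies $|c|+Y|\nabla c|\lesssim\jY^{-1}$. Also $|\nabla b_2|+|\dv\bb|\lesssim\jY^{-1}$. Hence
\[
\Big|I_U+I_V+\int\nabla G\cdot(\bb\cdot\nabla)\nabla\zeta\Big|\lesssim\int\jY^{-1}\Big(|\nabla G|+\frac{|G|}Y\Big)|\nabla\zeta|,
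\]
which is bounded as in \eqref{RW}. Next, since $\nabla G=W\nabla\zeta+\zeta\nabla W$,
\begin{align*}
-\int\nabla G\cdot(\bb\cdot\nabla)\nabla\zeta={}&\int\mathcal Q_W(\nabla\zeta)+\frac12\int W(\dv\bb)|\nabla\zeta|^2\\
&+\int\zeta\big[(\dv\bb)\nabla W+(\bb\cdot\nabla)\nabla W\big]\cdot\nabla\zeta .
\end{align*}
The last two integrals also obey \eqref{RW}.

\step{Step 2: Viscous Terms}
With $a=WU$,
\[
\int\nabla^2(a\zeta):\nabla^2\zeta=\int a|\nabla^2\zeta|^2-(\Delta a)|\nabla\zeta|^2-(\nabla^2a)\nabla\zeta\cdot\nabla\zeta-\zeta\nabla\Delta a\cdot\nabla\zeta .
\]
From \eqref{b1} we have $\eps|\nabla^2U|+\eps Y|\nabla^3U|\lesssim\jY^{-1}$ and $\eps(U+|\nabla U|)\lesssim h$. Therefore
\begin{align*}
\eps|\nabla^2a|&\lesssim\jY^{-1}W+h\|\nabla W\|_{C^2},\\
\eps|\nabla^3a|&\lesssim\jY^{-1}\big(Y^{-1}W+|\nabla W|\big)+h\|\nabla W\|_{C^2}.
\end{align*}
With Poincar\'e's inequality, this completes the proof.
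\end{proof}

\section{Positivity Estimate}

We first recall a Hardy-type inequality from \cite{GZ1}, where it is modeled on \cite{GI1}.

\begin{lemma}\label{l.hardy}
For $f\in H^1(\Omega)$ and $0<\nu\le1$, with a constant independent of $\nu$,
\[
\|f\|^2\lesssim\nu\eps\|\sqrt Uf_Y\|^2+\nu^{-2}\|Uf\|^2 .
\]
\end{lemma}

\begin{proof}
Apply $\int_0^\infty F^2\le4\int_0^\infty Y^2F_Y^2$ to $F=\chi(Y/\nu h)f$. This gives
\[
\int_0^\infty f^2\,dY\lesssim\int_0^{2\nu h}Y^2f_Y^2\,dY+\int_{\nu h}^\infty f^2\,dY .
\]
By \eqref{b2}, $Y^2\lesssim\nu\eps U$ in the first integral on the right, and $U\gtrsim\nu$ in the second.
\end{proof}

The level curves of our weight are orthogonal to the Euler streamlines. Put $\mu=v_e/u_e\in\Sc$.

\begin{lemma}\label{l.theta}
There is a smooth function $\theta$ on $\bar\Omega$, bounded with all its derivatives, such that $\nabla\theta=\theta_x[1,\mu]$ and $\inf\theta_x>0$.
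\end{lemma}

\begin{proof}
Extend $\mu$ smoothly to $\mathbb R\times[0,\infty)$, with compact support in $x$ and rapid decay in $Y$. Let $X(Y;x_0)$ solve $\p_YX=-\mu(X,Y)$ with $X(0;x_0)=x_0$. Then
\[
\p_{x_0}X=\exp\Big(-\int_0^Y\mu_x(X,Y')\,dY'\Big)
\]
is bounded above and below. By the decay of $\mu$, the function $X-x_0$ and all its derivatives are bounded. Define $\theta$ by $\theta(X(Y;x_0),Y)=x_0$. Differentiating in $Y$ gives $\theta_Y=\mu\theta_x$.
\end{proof}

\begin{proposition}[Positivity Estimate]\label{p.gar}
There is $K$, independent of $\eps$, such that for $W=e^{K\theta}$ and all $\zeta\in H^2_0(\Omega)$,
\begin{equation}\label{gar}
[\zeta]^2\le C\,B(WU\zeta,\zeta)+C\|\zeta\|^2 .
\end{equation}
Consequently $[\zeta]\lesssim|\zeta|_*+\|\zeta\|$.
\end{proposition}

\begin{proof}
In this proof $c,C_1,C_2$ do not depend on $K$, while $C_K$ may. Put
\[
J_0=\int W|\nabla\zeta|^2,\qquad J_1=\int WU^2|\nabla\zeta|^2,\qquad J_2=\eps\int WU|\nabla^2\zeta|^2 .
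\]
By Lemma \ref{l.theta},
\[
\mathcal Q_W(\eta)=KW\theta_xU^2\Big[\frac12\Big(1+\mu\frac VU\Big)|\eta|^2+(\eta_1+\mu\eta_2)\Big(\eta_1+\frac VU\eta_2\Big)\Big].
\]
If $V/U$ is replaced by $\mu$, the bracket is at least $\frac12|\eta|^2$. By \eqref{b2} it is therefore at least $\frac14|\eta|^2$ for small $\eps$. Thus $\int\mathcal Q_W(\nabla\zeta)\ge cKJ_1$.

Hardy's inequality for $\sqrt W\zeta$ gives $\|\sqrt W\zeta/Y\|\le2\sqrt{J_0}+C_K\|\zeta\|$. Hence \eqref{RW} implies
\[
|\mathcal R_W|\le C_1J_0+C_K\|\zeta\|\|\nabla\zeta\|+C_Kh\|\nabla\zeta\|^2 .
\]
Lemma \ref{l.hardy}, applied to the components of $\sqrt W\nabla\zeta$, gives
\[
J_0\le C_2\nu J_2+C_2\nu^{-2}J_1+C_K\eps\|\nabla\zeta\|^2 .
\]
First choose $\nu$ with $(C_1+1)C_2\nu\le\frac12$. Then choose $K$ with $cK\ge(C_1+1)C_2\nu^{-2}$. The identity \eqref{id} now yields
\[
B(WU\zeta,\zeta)\ge J_0+\tfrac12J_2-C_K\|\zeta\|\|\nabla\zeta\|-C_Kh\|\nabla\zeta\|^2 .
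\]
The weight is now fixed, and is bounded above and below. Taking $\eps$ small and using Young's inequality proves \eqref{gar}. The last assertion follows from \eqref{mult}.
\end{proof}

\section{Compactness Estimates}

Since $\Omega$ is unbounded, we must first rule out loss of mass at $Y=\infty$.

\begin{lemma}\label{l.far}
For $R\ge1$ and $\zeta\in H^2_0(\Omega)$, with a constant independent of $R$,
\[
\int_{Y\ge2R}\zeta^2\lesssim|\zeta|_*[\zeta]+(R^{-1}+h)[\zeta]^2 .
\]
\end{lemma}

\begin{proof}
Take $W=x\chi_R$ in Proposition \ref{p.id}, where $\chi_R=1-\chi(Y/R)$. On the support of $W$ we have $U\gtrsim1$, while $\jY^{-1}$, $b_2$, $W_Y$ and $\nabla^2W$ are $\mathcal O(R^{-1})$. Therefore
\[
\mathcal Q_W(\eta)\ge\tfrac12\chi_RU^2|\eta|^2-CR^{-1}|\eta|^2,\qquad |\mathcal R_W|\lesssim(R^{-1}+h)\|\nabla\zeta\|^2 .
\]
Together with \eqref{mult}, this bounds $\int_{Y\ge 2R}|\nabla\zeta|^2$. Now apply Poincar\'e's inequality in $x$.
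\end{proof}

We next identify the limiting operator. Each level set of $\psi_e^0$ is a graph over $[0,L]$, so the Euler equations give $\Delta\psi_e^0=F(\psi_e^0)$ for a smooth $F$. Differentiating in $Y$ shows that $F'(\psi_e^0)=q$. In particular $\ue\cdot\nabla q=0$, and the linearized Euler operator factors as
\begin{equation}\label{Le}
\Lc_e\xi:=\ue\cdot\nabla\Delta\xi+\np\xi\cdot\nabla\Delta\psi^0_e=\ue\cdot\nabla(\Delta-q)\xi .
\end{equation}

We call $(\eps_n,\zeta_n)$ a \emph{null sequence} if $\eps_n\to0$, $\zeta_n\in H^2_0(\Omega)$, $[\zeta_n]=1$ and $|\zeta_n|_*\to0$. Here the norms and the form $B$ are taken at $\eps=\eps_n$.

\begin{lemma}\label{l.limit}
Along a subsequence, a null sequence converges weakly in $H^1_0$ and strongly in $L^2$ to some $\zeta$. The function $\sigma=\ue\cdot\nabla\zeta$ is not identically zero, and it solves $\Delta\sigma=q\sigma$ in $\Omega$. For every $\xi\in C^\infty(\bar\Omega)$ with compact support in $\{Y>0\}$,
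\begin{equation}\label{lim}
B(\xi,\zeta_n)\longrightarrow\int\sigma\,(\Delta-q)\xi .
\end{equation}
\end{lemma}

\begin{proof}
The convergence follows from Rellich's theorem and Lemma \ref{l.far}. Proposition \ref{p.gar} gives $1\lesssim\|\zeta\|$. Since $2\int x\zeta\sigma=-\int u_e\zeta^2$, we conclude that $\sigma\not\equiv0$.

On the support of $\xi$ we have $\Lc\xi\to\Lc_e\xi$ uniformly. Thus $B(\xi,\zeta_n)\to-\int\zeta\Lc_e\xi$, which is \eqref{lim} by \eqref{Le}. If $\xi\in C_c^\infty(\Omega)$, then $|B(\xi,\zeta_n)|\le\|\xi\|_{\eps_n}|\zeta_n|_*\to0$. This gives the equation for $\sigma$.
\end{proof}

Fix an open disc $D$ centered on $\{L\}\times I$, with $\bar D\subset\{x>0,\ Y>0\}$ and $D\cap\{x=L\}\subset\{L\}\times I$. Fix a sequence $\xi_1,\xi_2,\dots$ that is dense in $C_c^\infty(D)$ for the $H^2$ norm. The following is our main a priori estimate.

\begin{proposition}\label{p.apriori}
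There are $d\ge0$ and $C,\eps_0>0$ such that, for $\eps\le\eps_0$ and $\zeta\in H^2_0(\Omega)$,
\begin{equation}\label{apriori}
[\zeta]\le C\Big(|\zeta|_*+\sum_{j=1}^d|B(\xi_j,\zeta)|\Big).
\end{equation}
\end{proposition}

\begin{proof}
Otherwise the statement fails with $d=C=n$ and $\eps_0=1/n$, for every $n$. This produces a null sequence with $B(\xi_j,\zeta_n)\to0$ for each $j$. Let $\sigma$ be as in Lemma \ref{l.limit}. By \eqref{lim} and density, $\int_\Omega\sigma(\Delta-q)\xi=0$ for all $\xi\in C_c^\infty(D)$. The same holds for $\xi\in C_c^\infty(\Omega)$, and hence for $\xi\in C_c^\infty(\Omega\cup D)$.

Extend $q$ smoothly to $D$, and extend $\sigma$ by zero. Then $\Delta\sigma=q\sigma$ in the connected open set $\Omega\cup D$, so $\sigma$ is smooth there. It vanishes on $D\cap\{x>L\}$. By the unique continuation theorem \cite{Ar}, a solution of this equation in a connected open set that vanishes on a nonempty open subset is zero. This contradicts Lemma \ref{l.limit}.
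\end{proof}

\section{Nondegenerate Flows}

\begin{proposition}\label{p.d0}
In each case of Theorem \ref{t.dir}, estimate \eqref{apriori} holds with $d=0$.
\end{proposition}

Case (c) is immediate. A function $\zeta\in H^2_0((0,\ell)\times(0,\infty))$ extends by zero to $\Omega$ and satisfies $\|\zeta\|\le\ell[\zeta]$, so the last term in \eqref{gar} can be absorbed. The multiplier $WU\zeta$ belongs to the same space as $\zeta$.

If \eqref{apriori} fails for $d=0$, then a null sequence exists. Cases (a) and (b) therefore follow from Lemma \ref{l.limit} and the next two lemmas.

\begin{lemma}
The function $\sigma$ of Lemma \ref{l.limit} satisfies the boundary conditions in \eqref{adjE}.
\end{lemma}

\begin{proof}
Let $\xi\in C^\infty(\bar\Omega)$ have bounded support, vanish on $\p\Omega$, and vanish near $\{x=0\}$. We first show that
\begin{equation}\label{vw}
\int\sigma(\Delta-q)\xi=0 .
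\end{equation}

\step{Step 1: The Outflow Edge}
Suppose that $\xi$ also vanishes near $\{Y=0\}$. We correct its normal derivative at $x=L$ by a layer of width $\eps=\eps_n$. Put $t=L-x$ and $\lambda(Y)=U(L,Y)$, and define
\[
\beta=\eps\,\chi\Big(\frac{3t}L\Big)\frac{\xi_x(L,Y)}{\lambda}\big(1-e^{-\lambda t/\eps}\big).
\]
On the support of $\beta$ we have $\lambda\gtrsim1$, and all derivatives of $\bU$ are uniformly bounded. Then $\xi+\beta\in H^2_0(\Omega)$ and $\|\xi+\beta\|_\eps\lesssim1$. Hence $B(\xi+\beta,\zeta_n)\to0$.

The most singular part of $\Lc\beta$ comes from
\[
(U\p_x^3-\eps\p_x^4)\big(\eps e^{-\lambda t/\eps}\big)=\eps^{-2}\lambda^3(U-\lambda)e^{-\lambda t/\eps},\qquad |U-\lambda|\lesssim t .
\]
Every other term either has at most two $x$-derivatives on the exponential, or has three together with the viscous factor $\eps$. Thus $|\Lc\beta|\lesssim\eps+\eps^{-1}e^{-ct/\eps}$, on a fixed bounded set. It follows that
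\[
|B(\beta,\zeta_n)|\le\|\zeta_n/t\|\,\|t\Lc\beta\|\lesssim\sqrt\eps .
\]
So $B(\xi,\zeta_n)\to0$, and \eqref{lim} gives \eqref{vw}.

\step{Step 2: The Wall}
For general $\xi$, put $\xi^\delta=\chi(Y/\delta)\xi$. Step 1 applies to $\xi-\xi^\delta$. Since $\xi$, its $x$-derivatives and $v_e$ are $\mathcal O(Y)$, we have $|\Lc_e\xi^\delta|\lesssim\delta^{-1}$. Therefore, as $\delta\to0$,
\[
\Big|\int\sigma(\Delta-q)\xi^\delta\Big|=\Big|\int\zeta\Lc_e\xi^\delta\Big|\lesssim\int_{Y\le2\delta}\frac{|\zeta|}Y\longrightarrow0 .
\]
This proves \eqref{vw}.

\step{Step 3: Regularity}
Odd reflection across the three sides of $\Omega$ shows two things. First, $\Delta$ maps $H^2\cap H^1_0$ onto $L^2$. Second, after mollifying and cutting off, smooth functions with bounded support that vanish on $\p\Omega$ are dense in $H^2\cap H^1_0$.

Let $\rho\in C_c^\infty((0,L])$. Applying \eqref{vw} to $\rho\xi$ and using density, we get
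\[
\int\rho\sigma\,\Delta\xi=\int\sigma\,(q\rho\xi-2\rho'\xi_x-\rho''\xi)\qquad\text{for all }\xi\in H^2\cap H^1_0 .
\]
The right side is a bounded functional on $H^1_0$, so it equals $\int\tau\Delta\xi$ for some $\tau\in H^1_0$. Since $\Delta$ is onto, $\rho\sigma=\tau$.
\end{proof}

\begin{lemma}
Under the assumptions of Theorem \ref{t.dir}(b), the flow $\ue$ is nondegenerate.
\end{lemma}

\begin{proof}
Let $\zeta,\sigma$ be as in Definition \ref{d.nondeg}. The equation for $\sigma$ reads $\dv(u_e^2\nabla(\sigma/u_e))=0$. We pass to the von Mises coordinates $(x,s)$, $s=\psi^0_e$, and write $Z(x,s)=\zeta$. In the rest of the proof, derivatives and integrals refer to $(x,s)$. Then $\sigma/u_e=Z_x$, and
\[
\dv(A\nabla Z_x)=0,\qquad A=u_e\begin{pmatrix}1&-v_e\\-v_e&u_e^2+v_e^2\end{pmatrix}.
\]
By the Euler equations, $|A_x|\le C\|\nabla P_e\|_{L^\infty}$, where the gradient of $P_e$ is the physical one and $C=C(c_0,C_0)$. Away from $x=0$ we have $Z_x\in H^1$, and $\nabla Z=0$ on $\{x=L\}$.

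Test with $\rho Z$, where $\rho=x(1-\chi(x/a))$, and integrate by parts in $x$. With $e_1=[1,0]$,
\[
\frac12\int(\rho A)_x\nabla Z\cdot\nabla Z+\int(\rho'ZA)_x\,e_1\cdot\nabla Z=0 .
\]
Let $a\to0$. The term containing $\rho''$ is bounded by $C\int_{x\le2a}|Z/x||\nabla Z|$, which tends to zero. We obtain
\[
\int\frac12A\nabla Z\cdot\nabla Z+Z_x\,e_1\cdot A\nabla Z=-\int\frac x2A_x\nabla Z\cdot\nabla Z+Z\,e_1\cdot A_x\nabla Z .
\]
The right side is at most $CL\|\nabla P_e\|_{L^\infty}\|\nabla Z\|^2$. With $\alpha_1=Z_x-v_eZ_s$ and $\alpha_2=u_eZ_s$, the integrand on the left is
\[
u_e\big(\tfrac32\alpha_1^2+\tfrac12\alpha_2^2+\mu\alpha_1\alpha_2\big)\ge u_e\big(\tfrac12\alpha_1^2+\tfrac14\alpha_2^2\big)\ge c|\nabla Z|^2,
\]
because $|\mu|\le1$. Here $c=c(c_0,C_0)$. If $\kappa$ is small, then $Z=0$.
\end{proof}

\section{Uniform Estimates and Nonlinearities}

Since $Y|\nabla\bU|\lesssim1$, Hardy's inequality gives
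\begin{equation}\label{Lg}
\|\bw\cdot\nabla\bU\|\lesssim\|\nabla\bw\|,\qquad \|\mathbb L\bw\|\lesssim\|\bw\|_{H^2}\qquad\text{if }\bw|_{Y=0}=0 .
\end{equation}

\begin{lemma}\label{l.H3}
Let $\bff\in L^2$ and $\phi\in H^2_0(\Omega)$ satisfy $B(\phi,\zeta)=\int\bff\cdot\np\zeta$ for all $\zeta\in H^2_0(\Omega)$. Then $\phi\in H^3$ and $\|\np\phi\|_\X\lesssim\|\phi\|_\eps+\|\bff\|$.
\end{lemma}

\begin{proof}
By \eqref{Lg}, $\eps\Delta^2\phi=\curl\mathbf F$ with $\|\mathbf F\|\lesssim\|\bff\|+\|\nabla^2\phi\|$. On a bounded convex polygon, $\Delta^2$ is an isomorphism from $H^3\cap H^2_0$ onto $H^{-1}$ \cite[Corollary 7.3.2.5]{Gr}. Take a partition of unity in $Y$ made of translates of one bump function, and apply this result on the corresponding rectangles. The commutators have order three, so they map $H^2$ to $H^{-1}$. Summing the squares gives
\[
\|\phi\|_{H^3}\lesssim\eps^{-1}\|\mathbf F\|+\|\phi\|_{H^2}\lesssim\eps^{-\frac32}\big(\|\phi\|_\eps+\|\bff\|\big).\qedhere
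\]
\end{proof}

\begin{lemma}\label{l.nl}
For $\bw,\bw'\in H^2(\Omega)$,
\[
\|\bw\|_{L^\infty}\lesssim\eps^{-\frac34}\|\bw\|_\X,\qquad \|\bw\cdot\nabla\bw'\|\lesssim\eps^{-\frac54}\|\bw\|_\X\|\bw'\|_\X .
\]
\end{lemma}

\begin{proof}
The first bound is Agmon's inequality $\|\bw\|_{L^\infty}^2\lesssim\|\bw\|\|\bw\|_{H^2}$. The second follows from the first.
\end{proof}

Appendix \ref{a.ex} combines these bounds with \eqref{apriori} to prove Theorems \ref{t.main} and \ref{t.dir}.

\appendix

\section{Construction of Profiles}

The scheme is that of \cite{GN,GI2,GZ1}. We give proofs because we need every order, every length, and an arbitrary pressure gradient.

\subsection{Specification of the Profiles}

The vorticity form of \eqref{NS} is $\mathcal N(\Psi)=0$, where
\[
\mathcal N(\Psi)=\np\Psi\cdot\nabla\Delta\Psi-h^2\Delta^2\Psi .
\]
At the wall we require
\begin{equation}\label{wall}
\begin{gathered}
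\psi_e^k(x,0)=-\psi_p^{k-1}(x,0),\qquad \p_y\psi_p^k(x,0)=-\p_Y\psi^k_e(x,0)\qquad(1\le k\le N),\\
\psi_e^{N+1}=-\psi_p^N(x,0)\chi(Y).
\end{gathered}
\end{equation}
These conditions give $\Psi=0$ and $\bU=[u_b,0]$ on $\{Y=0\}$.

Let $\Psi_e$ be the first sum in \eqref{exp}. Then $\mathcal N(\Psi_e)$ is a polynomial in $h$ with coefficients in $\Sc$, and its constant term is zero. The next $N$ coefficients vanish if, with $\psi_e^{-1}=0$,
\begin{equation}\label{outer}
\Lc_e\psi_e^k=\Delta^2\psi_e^{k-2}-\sum_{0<j<k}\np\psi_e^j\cdot\nabla\Delta\psi_e^{k-j}\qquad(1\le k\le N).
\end{equation}

In the layer variables, $\mathcal N(h\Theta(x,y))=h^{-1}\mathcal M(\Theta)$, where
\[
\mathcal M(\Theta)=(\Theta_y\p_x-\Theta_x\p_y)\Delta_h\Theta-\Delta_h^2\Theta,\qquad\Delta_h=\p_y^2+h^2\p_x^2 .
\]
Since $\psi_e^0(x,0)=0$, the function $T=h^{-1}\Psi_e(x,hy)$ is smooth in $h\in[0,1]$, and its derivatives grow at most polynomially in $y$. Its Taylor coefficients in $h$ are
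\[
T_k=\sum_{j=0}^{k+1}\frac{y^{k+1-j}}{(k+1-j)!}\,\p_Y^{k+1-j}\psi_e^j(x,0)\qquad(0\le k\le N).
\]
Consider
\begin{equation}\label{diff}
\mathcal M\Big(T+\sum_{k=0}^Nh^k\psi_p^k\Big)-\mathcal M(T).
\end{equation}
Each of its terms contains a derivative of some $\psi_p^k$, so it is a smooth function of $h\in[0,1]$ with values in $\Sc$. Let $M_k$ be its Taylor coefficients.

We have $T_0+\psi_p^0=\int_0^y\bar u$. At $h=0$, $\mathcal M(\Theta)=\p_y(\Theta_y\Theta_{xy}-\Theta_x\Theta_{yy}-\Theta_{yyy})$. The expression in parentheses equals $U_0U_0'$ both for $\Theta=T_0+\psi^0_p$, by \eqref{Pr}, and for $\Theta=T_0$. Hence $M_0=0$. The equations for the Prandtl correctors are
\begin{equation}\label{inner}
M_k=0\qquad(1\le k\le N).
\end{equation}
Their principal part is the linearized Prandtl operator
\[
\Pc\phi=\bar u\phi_{xy}+\bar u_x\phi_y+\bar v\phi_{yy}-\bar u_y\phi_x-\phi_{yyy}.
\]

\subsection{Construction of Layers}

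In both lemmas below we extend the problem beyond $[0,L]$. This avoids compatibility conditions at the corners.

\begin{lemma}\label{l.euler}
For $f\in\Sc$ and $\beta\in C^\infty([0,L])$, there is $\psi\in\Sc$ with $\Lc_e\psi=f$ and $\psi(x,0)=\beta$.
\end{lemma}

\begin{proof}
Subtracting $\beta\chi(Y)$, we may assume $\beta=0$. In the coordinates $(x,s)$, $s=\psi_e^0$, we have $\ue\cdot\nabla=u_e\p_x$. Integrating in $x$ at fixed $s$ gives $\eta$ with $\ue\cdot\nabla\eta=f$. Since $s$ is comparable to $Y$ and the change of variables has bounded derivatives, $\eta\in\Sc$. By \eqref{Le}, it remains to solve $(\Delta-q)\psi=\eta$.

Extend $\eta$ and $\log(u_e/u_\infty)$ smoothly to $\tilde\Omega=(-1,L+1)\times(0,\infty)$, keeping their decay. Define $q=\Delta u_e/u_e$ there. On $H^1_0(\tilde\Omega)$ the form
\[
\int|\nabla\psi|^2+q\psi^2=\int u_e^2|\nabla(\psi/u_e)|^2
\]
is coercive, so there is a solution $\psi\in H^1_0(\tilde\Omega)$. Testing with $\rho^2\psi$, where $\rho=(R+\min(Y,Y_1))^k$, gives
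\[
\int u_e^2|\nabla(\rho\psi/u_e)|^2=\int|\nabla\rho|^2\psi^2-\int\rho^2\eta\psi .
\]
Since $|\nabla\rho|\le k\rho/R$, the first term on the right is absorbed for large $R$. Letting $Y_1\to\infty$ shows that $\jY^k\psi\in L^2$ for all $k$. Local elliptic estimates, in the interior and at the flat boundary $Y=0$, now show that the restriction of $\psi$ to $\bar\Omega$ is in $\Sc$.
\end{proof}

\begin{lemma}\label{l.prandtl}
For $f\in\Sc$ and $\beta\in C^\infty([0,L])$, there is a smooth $\phi$ with
\[
\Pc\phi=f,\qquad\phi(x,0)=0,\qquad\phi_y(x,0)=\beta,\qquad\phi_y\in\Sc .
\]
\end{lemma}

\begin{proof}
Subtracting $\beta y\chi(y)$, we may assume $\beta=0$.

\step{Step 1: Reduction}
We seek $\phi=\bar u\int_0^yQ$ with $Q\in\Sc$, and with $Q(x,0)=0$ if $u_b>0$. Such a $\phi$ has the required boundary values and decay. By the $y$-derivative of \eqref{Pr}, the nonlocal terms cancel:
\[
\Pc\phi=\bar u^2Q_x+\bar u\bar vQ_y-\bar uQ_{yy}-3\bar u_yQ_y+(2\bar u\bar u_x+2\bar v\bar u_y-3\bar u_{yy})Q .
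\]
Change variables to $z=U_0(x)y$. This replaces the unbounded drift $\bar v$ by $\bar uU_0'y+\bar vU_0$, which is bounded with all its derivatives.

Put $r(z)=\tanh z$ if $u_b=0$, and $r=1$ if $u_b>0$. By (P), $\bar u/r$ is smooth, bounded below, and bounded with all its derivatives. After division by $U_0^2\bar u/r^3$ and renaming $f$, the equation becomes
\begin{equation}\label{Qeq}
ar^4Q_x-(r^3Q_z)_z+br^3Q_z+cr^2Q=r^2f .
\end{equation}
Here $a,b,c$ are bounded with all their derivatives, $\inf a>0$, and $f\in\Sc$. Extend $a,b,c,f$ to $x\in[-1,L]$ with the same properties, and with $f=0$ near $x=-1$.

\step{Step 2: Existence and Decay}
Let $\mathcal D=C_c^\infty([0,\infty))$ if $u_b=0$, and $\mathcal D=C_c^\infty((0,\infty))$ if $u_b>0$. Let $\mathcal V$ be the completion of $\mathcal D$ in the norm $(\int r^3Q_z^2+r^2Q^2\,dz)^{1/2}$. For each $\nu>0$,
\begin{equation}\label{interp}
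\int r^2Q^2\,dz\le\nu\int r^3Q_z^2\,dz+C_\nu\int r^4Q^2\,dz .
\end{equation}
This is trivial for $r=1$. For $r=\tanh z$ it follows from Hardy's inequality $\int_0^1zQ^2\lesssim\int_0^2z^3Q_z^2+\int_1^2Q^2$, together with $r^2\le\nu r+C_\nu r^4$.

Solve \eqref{Qeq} by Galerkin's method, with a basis in $\mathcal D$ and zero data at $x=-1$. The approximations $Q_n$ are smooth in $x$ and vanish near $x=-1$. Differentiate their equations $j$ times in $x$, and test with $\p_x^jQ_n$. By \eqref{interp},
\[
\frac d{dx}\int ar^4|\p_x^jQ_n|^2\,dz+\|\p_x^jQ_n\|_{\mathcal V}^2\le C_j\Big(1+\int r^4|\p_x^jQ_n|^2\,dz+\sum_{i<j}\|\p_x^iQ_n\|_{\mathcal V}^2\Big).
\]
Gronwall's inequality and induction on $j$ give bounds uniform in $n$. In the limit we obtain a weak solution $Q\in C^\infty([-1,L];\mathcal V)$ with $Q|_{x=-1}=0$. The estimate with $j=0$, applied to a difference, shows that it is unique.

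The equation for $(1+z)^kQ$ has the same form as \eqref{Qeq}. Solving it and using uniqueness, we find $(1+z)^kQ\in C^\infty([-1,L];\mathcal V)$ for all $k$. Where $r$ is bounded below, \eqref{Qeq} expresses $Q_{zz}$ through terms with fewer $z$-derivatives. This gives smoothness and rapid decay on $z\ge z_0$ for any $z_0>0$, and on $z\ge0$ if $u_b>0$.

\step{Step 3: Smoothness at a Wall at Rest}
Let $u_b=0$. Test functions need not vanish at $z=0$, so the weak formulation gives
\[
r^3Q_z=\int_0^z\big(ar^4Q_x+br^3Q_z+cr^2Q-r^2f\big)\,dz' .
\]
Membership in $\mathcal V$ implies $|\p_x^jQ|\lesssim z^{-1}$ near $z=0$. We may therefore integrate the second term by parts, and obtain
\begin{equation}\label{boot}
Q_z=bQ+\Big(\frac zr\Big)^3\int_0^1t^2H(x,tz)\,dt,
\end{equation}
where $H=z^{-2}\big(ar^4Q_x+(cr^2-(br^3)_z)Q-r^2f\big)$. The coefficients of $Q_x$, $Q$ and $f$ in $H$ are smooth up to $z=0$.

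By \eqref{boot}, $|\p_x^jQ_z|\lesssim z^{-1}$, and so $|\p_x^jQ|\lesssim|\log z|$, for all $j$. A second application shows that every $\p_x^jQ$ is continuous up to $z=0$. Finally, if every $\p^j_xQ$ is $C^k$ in $z$, then \eqref{boot} shows that each is $C^{k+1}$. Hence $Q\in\Sc$.
\end{proof}

\begin{proposition}\label{p.exist}
Under (E) and (P), there is an expansion of every order $N$.
\end{proposition}

\begin{proof}
Suppose the profiles with index less than $k$ are known. Lemma \ref{l.euler} gives $\psi_e^k$ satisfying \eqref{outer} and the first condition in \eqref{wall}.

Write $T_k=T_k'+\psi_e^{k+1}(x,0)$, where $T_k'$ is now known. We will have $\psi^{k+1}_e(x,0)=-\psi^k_p(x,0)$. Thus $T_k+\psi_p^k=T_k'+\phi$, with $\phi=\psi_p^k-\psi_p^k(x,0)$.

Let $\Pc_\infty$ be the operator $\Pc$ with $[\bar u,\bar v]$ replaced by $[\p_yT_0,-\p_xT_0]$. It annihilates functions of $x$ alone, and the coefficients of $\Pc-\Pc_\infty$ lie in $\Sc$. Therefore
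\[
M_k=\p_y\Pc\phi+\p_y(\Pc-\Pc_\infty)T_k'+(\text{known terms in }\Sc)=:\p_y\Pc\phi+F_k ,
\]
with $F_k\in\Sc$ known. By Lemma \ref{l.prandtl} we can solve $\Pc\phi=\int_y^\infty F_k$ with $\phi(x,0)=0$ and $\phi_y(x,0)=-\p_Y\psi_e^k(x,0)$. Set $\psi_p^k=-\int_y^\infty\phi_y$. This closes the induction.
\end{proof}

\subsection{Estimates of Profiles}

\begin{lemma}\label{l.prof}
An expansion of order $N$ satisfies \eqref{b1} and \eqref{b2}, and converges to $\ue$ with all derivatives, uniformly on each set $\{Y\ge\delta\}$, $\delta>0$. Moreover, for some pressure $P_s$,
\begin{equation}\label{res}
\bU\cdot\nabla\bU-\eps\Delta\bU+\nabla P_s=\mathbf r,\qquad\|\mathbf r\|\lesssim\eps^{\frac{N+1}2}.
\end{equation}
\end{lemma}

\begin{proof}
The convergence, the first bound in \eqref{b1}, and the decay of $\p_x^jV$ are read off from \eqref{exp}. The factor $Y$ in the second bound comes from $V=-\int_0^YU_x$.

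Write $U=\bar u(x,y)+(u_e-U_0)+R$. Then $R=0$ on the wall, $|R|\lesssim h$ and $|R_Y|\lesssim1$, so $|R|\lesssim h\min(1,y)$. By (P), $\bar u\gtrsim\min(1,y)$. For $h\le Y_0$ and $Y\le Y_0$ we have $|u_e-U_0|\lesssim Y\le Y_0\min(1,y)$. This proves the lower bound in \eqref{b2} on $\{Y\le Y_0\}$, for a small fixed $Y_0$. On $\{Y\ge Y_0\}$ it follows from $U\to u_e$.

Next, both $V-v_e$ and $(U-u_e)v_e$ are $\mathcal O(\min(Y,h))$, hence $\mathcal O(hU)$. Dividing
\[
Vu_e-Uv_e=(V-v_e)u_e-(U-u_e)v_e
\]
by $Uu_e$ gives the second bound in \eqref{b2}.

Finally, \eqref{outer}, \eqref{inner} and Taylor's formula for \eqref{diff} give
\[
\mathcal N(\Psi)=h^{N+1}R_e(x,Y)+h^NR_p(x,y),
\]
with $R_e,R_p$ bounded in $\Sc$ uniformly in $h$. The field $\mathbf r=[-\int_Y^\infty\mathcal N(\Psi)\,dY',0]$ has curl $\mathcal N(\Psi)$ and satisfies $\|\mathbf r\|\lesssim h^{N+1}$. Since $\Omega$ is simply connected, \eqref{res} follows.
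\end{proof}

\section{Existence and Uniqueness of Remainder}\label{a.ex}

Fix $d$ for which \eqref{apriori} holds. In the cases of Theorem \ref{t.dir} we take $d=0$, by Proposition \ref{p.d0}. Let $E$ be the span of the traces $\np\xi_j|_{x=L}$, $1\le j\le d$.

\begin{proposition}[Linear Existence]\label{p.lin}
There is a linear map $\bff\mapsto(\phi,c)$ from $L^2(\Omega)^2$ to $H^2_0(\Omega)\times\mathbb R^d$ such that $\Phi=\phi+\sum_jc_j\xi_j$ satisfies
\begin{equation}\label{linprob}
B(\Phi,\zeta)=\int\bff\cdot\np\zeta\qquad\text{for all }\zeta\in H^2_0(\Omega),
\end{equation}
and $\|\np\Phi\|_\X+|c|\lesssim\|\bff\|$. If $d=0$, the solution of \eqref{linprob} in $H^2_0(\Omega)$ is unique.
\end{proposition}

\begin{proof}
Let $\mathcal A:H^2_0\to H^{-2}$ be the operator $\phi\mapsto B(\phi,\cdot)$. If $\bU$ is replaced by $[u_\infty,0]$, then $B(\phi,\phi)=\eps\|\nabla^2\phi\|^2$, and the operator is invertible. The difference between the two operators is compact, because it has lower order and its coefficients tend to zero as $Y\to\infty$. So $\mathcal A$ is Fredholm of index zero.

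Equip $\mathcal H=H^2_0\times\mathbb R^d$ with the Hilbert norm $(\|\phi\|_\eps^2+|c|^2)^{1/2}$. The operator $\tilde{\mathcal A}(\phi,c)=B(\Phi,\cdot)$ from $\mathcal H$ to $H^{-2}$ is Fredholm of index $d$. Estimate \eqref{apriori} says that
\[
[\zeta]\lesssim\|\tilde{\mathcal A}^*\zeta\|_{\mathcal H^*}.
\]
Hence $\tilde{\mathcal A}^*$ is injective and $\tilde{\mathcal A}$ is onto. If $d=0$, it is bijective.

Let $(\phi,c)$ be the solution of \eqref{linprob} that is orthogonal to $\ker\tilde{\mathcal A}$. It depends linearly on $\bff$. By the closed range theorem, the functional $\langle(\phi,c),\cdot\rangle_{\mathcal H}$ equals $\tilde{\mathcal A}^*\zeta$ for some $\zeta\in H^2_0$, and then $[\zeta]\lesssim\|(\phi,c)\|_{\mathcal H}$. Therefore
\[
\|(\phi,c)\|_{\mathcal H}^2=B(\Phi,\zeta)=\int\bff\cdot\np\zeta\lesssim\|\bff\|\,\|(\phi,c)\|_{\mathcal H}.
\]
Now apply Lemma \ref{l.H3} to $\phi$, with force $\bff-\sum_jc_j\mathbb L\np\xi_j$. By \eqref{Lg}, this force has norm $\lesssim\|\bff\|$.
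\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.dir}]
Write $\mathcal G\bff=\np\Phi$ for the solution in Proposition \ref{p.lin}. On $H^2(\Omega)^2$, with the norm $\|\cdot\|_\X$, define
\[
\mathcal T\bw=\bg-\mathcal G\big(\mathbf r+\mathbb L\bg+\bw\cdot\nabla\bw\big).
\]
By \eqref{res}, \eqref{Lg} and Lemma \ref{l.nl},
\begin{align*}
\|\mathcal T\bw\|_\X&\le C\eps^\gamma+C\eps^{-\frac54}\|\bw\|_\X^2,\\
\|\mathcal T\bw-\mathcal T\bw'\|_\X&\le C\eps^{-\frac54}\big(\|\bw\|_\X+\|\bw'\|_\X\big)\|\bw-\bw'\|_\X .
\end{align*}
Take $\delta=1/(4C)$. Since $\gamma>\frac54$, the map $\mathcal T$ is a contraction of the ball $\|\bw\|_\X\le\delta\eps^{5/4}$ for small $\eps$. Its fixed point satisfies $\|\bw\|_\X\le2C\eps^\gamma$, and the associated coefficients satisfy $|c|\lesssim\eps^\gamma$.

The field $\bU^{NS}=\bU+\bw$ is divergence free. It satisfies the wall condition, and \eqref{BC} holds with $\mathbf e=\sum_jc_j\np\xi_j|_{x=L}$. By \eqref{linprob} and \eqref{res}, the field $\bU^{NS}\cdot\nabla\bU^{NS}-\eps\Delta\bU^{NS}$ is curl free, hence a gradient. Thus \eqref{NS} holds, and Lemma \ref{l.nl} completes \eqref{mainest}.

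Finally let $d=0$, and let $\bU+\bw'$ be another solution with the same data and $\|\bw'\|_\X\le\delta\eps^{5/4}$. The field $\bw'-\bg$ is divergence free and lies in $H^2\cap H^1_0$, so it equals $\np\phi$ for some $\phi\in H^2_0(\Omega)$. By the uniqueness in Proposition \ref{p.lin}, $\bw'$ is a fixed point of $\mathcal T$. Hence $\bw'=\bw$.
\end{proof}

\end{document}
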